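\documentclass[12pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{mathtools,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\usepackage{geometry}

\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}
\numberwithin{equation}{section}

\DeclareMathOperator{\scal}{R}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Span}{span}
\DeclareMathOperator{\re}{Re}
\newcommand{\R}{\mathbb R}

\title[Entire graphs of negative scalar curvature]{Entire graphs of uniformly negative scalar curvature in dimensions four and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $n\ge4$ we construct a smooth function on $\R^n$ whose graph has scalar curvature at most $-1$. Hence the theorem of Efimov and Heinz on negatively curved graphs has no analogue for scalar curvature in these dimensions.
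\end{abstract}

\maketitle

\section{Introduction}

By work of Efimov and Heinz \cite{Heinz}, the Gaussian curvature of an entire graph in $\R^3$ cannot be bounded away from zero. Efimov \cite{Efimov} later excluded a negative upper bound for all complete surfaces in $\R^3$. In higher dimensions, Chern \cite{Chern} showed that the scalar curvature $\scal$ of an entire graph has no positive lower bound. This raises the question whether it can have a negative upper bound. Completeness alone is no obstruction, as Okayasu \cite{Okayasu} found complete hypersurfaces of constant negative scalar curvature in $\R^4$. For entire graphs, a negative upper bound was ruled out by Elbert \cite{Elbert} and by Hasanis--Vlachos \cite{HV} under conditions on the second fundamental form, and by Fontenele \cite{Fontenele} when the mean curvature is bounded.

We show that such conditions cannot be dropped once the dimension is at least four:

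\begin{theorem}\label{thm main}
For every $n\ge4$ there exists $f\in C^\infty(\R^n)$ whose graph in $\R^{n+1}$ satisfies
\[
\scal\le-1.
\]
\end{theorem}

This decides the question in every dimension except $n=3$, which we leave open. Our method uses the curvature of a minimal surface of codimension two in $\R^4$, and the corresponding objects in $\R^3$ are straight lines.

It suffices to treat $n=4$. We work on $\R^2\times T^2$, where $T^2=(\R/2\pi\mathbb Z)^2$ has coordinates $y_1,y_2$. For a function $f$ we write
\[
p=\nabla f,\qquad S=\nabla^2f,\qquad W=\sqrt{1+|p|^2}.
\]
Its graph has metric $g=\delta+df\otimes df$, second fundamental form $A=S/W$, and scalar curvature
\[
\scal=\scal(p,S)=(\tr_gA)^2-|A|_g^2.
\]
Norms without a subscript are Euclidean. The construction has three ingredients.

\subsection{Slicing by minimal surfaces}

Let $(t,r)$ be Euclidean coordinates on $\R^2$, and for $-3\le r\le-1$ set
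\begin{equation}\label{eq v}
v=y_1-\arcsin(e^r\cos y_2).
\end{equation}
The joint level sets of $(t,v)$ are translates of a piece of Scherk's doubly periodic minimal surface. The Hessian of $\arcsin(e^r\cos y_2)$ has determinant $-e^{2r}(1-e^{2r}\cos^2y_2)^{-2}$. Hence these surfaces have principal curvatures $\pm k$, where $k\ge k_0$ for an absolute constant $k_0>0$. We fix
\[
\kappa=k_0^2/5.
\]
Our building block is the corrugation $\psi(t)\cos(Nv)$, with $\psi$ convex and $N$ large. Most of its graph consists of steep walls, which are close to products of Scherk's surface with a plane and therefore have $\scal\approx-2k^2$. Along the crests between the walls, negative scalar curvature comes from the convexity of $\psi$.

\subsection{Extension over polygons}

The building block covers only a strip of $\R^2$, so we enlarge the domain in small steps. The next definition lists what is passed from one step to the next.

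Let $K\subset\R^2$ be a compact convex polygon. For an edge $E$ of $K$, let $t_E$ be a nonconstant affine function vanishing on $E$. A \emph{phase} on $E$ is a function $w_E$ such that $w_E-y_1\in C^\infty(E\times T^2)$ and $\partial_{y_1}w_E>0$. At each point of $E\times T^2$ it determines a space of symmetric bilinear forms
\[
\mathcal S_E=\Sym^2\Span(dt_E,dw_E),
\]
which does not depend on how $w_E$ is extended off $E\times T^2$. We write $\dist$ for distance with respect to $|\cdot|_g$.

\begin{definition}\label{def admissible}
A function $f\in C^\infty(K\times T^2)$ is \emph{admissible} if the edges of $K$ carry phases such that
\begin{enumerate}
\item[(a)] $\scal<-\kappa/3$ over $K$;
\item[(b)] $\scal<-\kappa/2$ and $\dist(A,\mathcal S_E)^2>\kappa$ over each edge $E$;
\item[(c)] $\scal<-\kappa$ and $\dist(A,\mathcal S_E+\mathcal S_{E'})^2>\kappa$ over each vertex $E\cap E'$.
\end{enumerate}
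\end{definition}

\begin{theorem}\label{thm extension}
Let $K$ be a compact convex polygon and let $t$ be an affine function with $|\nabla t|=1$. Suppose that the line $\{t=0\}$ meets the interior of $K$, contains no vertex, and is parallel to no edge. If $K\cap\{t\ge0\}$ has diameter at most $1$, then every admissible function over $K\cap\{t\le0\}$ extends to an admissible function over $K$.
\end{theorem}

Neither the size of the step nor the constant $\kappa$ depends on the given function. Thus Theorem~\ref{thm extension} can be iterated until the plane is exhausted.

\subsection{Changing the slicing}

To prove Theorem~\ref{thm extension} we pass, within a thin layer along $\{t=0\}$, from the given function to a new building block. We first add three waves of tiny amplitude, each growing faster than the previous one. To leading order they solve a common linear elliptic equation, which keeps the scalar curvature negative. The last wave has phase $v$, and once it is tall enough we cut off the old function.

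Handing over from one exponential wave to a faster one is the mechanism in the counterexamples to unique continuation of Pli\'s and Cohen, cf.\ \cite[Section~13.6]{Hormander}. The use of corrugations of successively higher frequency goes back to Nash and Kuiper \cite{Nash,Kuiper}. No results from these works are needed below.

\section{Proof of the main theorem}

In this section we compute the curvature of the building block and deduce Theorem~\ref{thm main} from Theorem~\ref{thm extension}. Let $J$ denote the rotation of $\R^2$ by $\pi/2$.

\begin{lemma}\label{lem formula}
In a Euclidean orthonormal basis write $p=(P,Q)\in\R^2\times\R^2$ and
\[
S=\begin{pmatrix}B&M\\M^T&D\end{pmatrix}
\]
with $2\times2$ blocks. Then
\begin{align*}
\tfrac12W^4\scal={}&(1+|Q|^2)\det B+(1+|P|^2)\det D\\
&+(\tr D)B(JP,JP)-2B(JP,JMQ)\\
&+(\tr B)\bigl(\tr D+D(JQ,JQ)\bigr)-2D(JQ,JM^TP)\\
&-|M|^2-|M^TJP|^2-|MJQ|^2.
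\end{align*}
\end{lemma}

\begin{proof}
Let $\sigma_j$ be the sum of the principal $j\times j$ minors. In an orthonormal basis in which $g=\operatorname{diag}(W^2,1,1,1)$ one reads off
\[
\tfrac12W^4\scal=\sigma_2(S)+\frac d{d\varepsilon}\Big|_{\varepsilon=0}\sigma_3(S+\varepsilon\,p\otimes p),
\]
and this formula holds in every orthonormal basis by invariance. We have $\sigma_2(S)=\det B+\det D+\tr B\tr D-|M|^2$. The principal submatrix $\left(\begin{smallmatrix}B&b\\b^T&d\end{smallmatrix}\right)$, with corresponding components $(P,q)$ of $p$, contributes
\[
q^2\det B+d\,B(JP,JP)-\langle b,JP\rangle^2-2q\,B(JP,Jb)
\]
to the derivative. Summing over the two submatrices containing $B$ and the two containing $D$ gives the result.
\end{proof}

To verify the distance conditions we use the following observation. If all forms in a linear space $\mathcal S$ vanish on a pair $(X,Y)$ of nonzero vectors, then
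\begin{equation}\label{eq dist}
\dist(A,\mathcal S)\ge\frac{|S(X,Y)|}{W|X|_g|Y|_g}\ge\frac{|S(X,Y)|}{W^3|X||Y|}.
\end{equation}

From now on $N$ is a large integer and
\[
\mu=N^{2/5},\qquad\theta=Nv,\qquad m=N|\nabla v|\ge N.
\]
The symbols $O$, $o$, $\gtrsim$ and $\asymp$ refer to $N\to\infty$ and are uniform in the point. We use the orthonormal frame consisting of $e_1=\partial_t$, $e_2=\nabla v/|\nabla v|$, and principal directions $e_3,e_4$ of the level sets of $(t,v)$. The form $V=\nabla^2v/|\nabla v|$ is bounded, satisfies $V(e_1,\cdot)=0$, and equals $\operatorname{diag}(k,-k)$ on $\Span(e_3,e_4)$. For $f=F+\psi(t)\cos\theta$ we put $h=m\psi\sin\theta$ and obtain
\begin{equation}\label{eq jets}
\begin{aligned}
p&=\nabla F+\psi'\cos\theta\,e_1-h\,e_2,\\
S&=\nabla^2F-hV+
\begin{pmatrix}\psi''\cos\theta&-m\psi'\sin\theta\\-m\psi'\sin\theta&-m^2\psi\cos\theta\end{pmatrix}\oplus0.
\end{aligned}
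\end{equation}

Suppose that an edge $E$ is not parallel to $\{t=0\}$ and carries the phase $v+t$. We will use three test vectors. Let $X_E$ be a bounded vector field tangent to $E\times T^2$ with
\[
dt(X_E)=1,\qquad dv(X_E)=-1.
\]
Let $e$ be a unit vector tangent to $T^2$ with $dv(e)=0$. Then $e\in\Span(e_3,e_4)$, and there is a unit vector $e'\in\Span(e_3,e_4)$ with $V(e,e')=k$. Both $X_E$ and $e$ lie in the kernel of every form in $\mathcal S_E$.

\begin{lemma}\label{lem block}
Let $K$ be a compact convex polygon with no edge parallel to $\{t=0\}$. Consider $f=\psi(t)\cos\theta$, with phases $v+t$, on a part of $K\times T^2$ where $-3\le r\le-1$ and
\[
\psi\ge1,\qquad0<\psi'=O(\mu^2),\qquad\psi'^2\asymp\mu^2\psi,\qquad\psi''\asymp\mu^2.
\]
For large $N$ we have $\scal<-\kappa$ there, and $\dist(A,\mathcal S_E+\mathcal S_{E'})^2>\kappa$ at those points which lie over $E\cap E'$. Here $E=E'$ is allowed.
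\end{lemma}

\begin{proof}
We have $Q=0$, $\tr D=0$, $\det D=-k^2h^2$, and $\psi'\ge1$ for large $N$. Moreover,
\[
-\det B=m^2(\psi\psi''\cos^2\theta+\psi'^2\sin^2\theta)+O(N\psi\psi'')\gtrsim N^2\psi'^2.
\]
Lemma~\ref{lem formula} therefore gives, for some $c>0$,
\[
\tfrac12W^4\scal\le-cN^2\psi'^2-k^2h^2W^2.
\]

If $|h|\ge\psi'$, then $W^2\le3h^2$ and $\scal\le-2k^2/3$. Since $|e|_g=|e'|_g=1$ and $S(e,e')=-kh$, inequality \eqref{eq dist} shows that the squared distance is at least $k^2/3$.

If $|h|<\psi'$, then $W^2\le3\psi'^2$ and $-\scal\gtrsim N^2\mu^{-4}\to\infty$. In this case $\sin\theta=O(\mu/N)$, so that
\[
|S(X_E,X_{E'})|=N^2\psi|\cos\theta|+O(N\psi'+N\psi+\mu^2)\gtrsim N^2\psi.
\]
By \eqref{eq dist}, the distance is $\gtrsim N^2\psi/\psi'^3\gtrsim N^2\mu^{-4}\to\infty$.
\end{proof}

\begin{corollary}\label{cor start}
There is an admissible function over every compact convex polygon of diameter at most $1/2$.
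\end{corollary}

\begin{proof}
Choose $(t,r)$ such that $1/2\le t\le1$ and $-3\le r\le-1$ on the polygon, and such that $t$ is constant on no edge. Apply Lemma~\ref{lem block} with $\psi=\mu^2t^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm main}]
Let $\Delta_j\subset\R^2$ be the closed disc of radius $\sqrt j/10$ about the origin. Choose convex polygons $K_j$, $j\ge1$, with $\Delta_j\subset K_j\subset\operatorname{int}\Delta_{j+1}$. We choose them inductively in general position: among the lines through all their edges, no two are parallel and no three are concurrent.

One obtains $K_j$ from $K_{j+1}$ by cutting along the edge lines of $K_j$, one at a time. Each piece removed lies in $\Delta_{j+2}$ and is separated from $\operatorname{int}\Delta_j$ by a line, so its diameter is at most $2\sqrt2/10$. Corollary~\ref{cor start} gives an admissible function over $K_1$. Undoing the cuts by means of Theorem~\ref{thm extension}, we extend it to $K_2,K_3,\dots$. The result is a smooth function $f$ on $\R^2\times T^2$ with $\scal<-\kappa/3$.

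Lift $f$ to $\R^4$ and replace it by $\lambda f(\cdot/\lambda)$ with $\lambda^2=\kappa/3$. Then $\scal\le-1$. For $n>4$, take the product of the graph with $\R^{n-4}$.
\end{proof}

\section{Waves, cutoffs, and edges}

It remains to prove Theorem~\ref{thm extension}. Extend the given function to $f_0\in C^\infty(\R^2\times T^2)$. Let $E_0=K\cap\{t=0\}$, let $w$ be its phase, and put $Z=E_0\times T^2$. The two edges of $K$ which cross $\{t=0\}$ will be called the \emph{side edges}. We extend $w$ and the phases of the side edges slightly beyond the endpoints of $E_0$. Choose $r$ with $-3\le r\le-1$ on $K\cap\{t\ge0\}$, and define $v$ by \eqref{eq v}.

\begin{lemma}\label{lem elliptic}
At a point where $\scal(p,S)<0$, define a linear functional on symmetric forms by
\[
a(U)=\tr_gU-\frac{\tr_gA}{|A|_g^2}\langle A,U\rangle_g.
\]
Then $a(\xi\otimes\xi)>0$ for all $\xi\ne0$, and $\scal(p,U)<0$ for all nonzero $U\in\ker a$. If $U\in\ker a$ lies in a linear space $\mathcal S$ not containing $A$, then
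\[
-\scal(p,S+U)\ge\bigl(|\scal(p,S)|^{-1}+\dist(A,\mathcal S)^{-2}\bigr)^{-1}.
\]
\end{lemma}

\begin{proof}
The first claim follows from $|\tr_gA|<|A|_g$. Let $a(U)=0$ and write $U/W=sA+U^\perp$ with $\langle A,U^\perp\rangle_g=0$. Then $\tr_gU^\perp=0$, and hence
\[
-\scal(p,U)=s^2|\scal(p,S)|+|U^\perp|_g^2,\qquad
-\scal(p,S+U)=(1+s)^2|\scal(p,S)|+|U^\perp|_g^2.
\]
The first identity gives the second claim. If $U\in\mathcal S$, then $|U^\perp|_g\ge|s|\dist(A,\mathcal S)$, and minimizing over $s$ gives the last claim.
\end{proof}

Call a pair $(p,S)$ \emph{safe} if $\scal(p,S)<-\kappa$ and $\dist(A,\Sym^2\Pi)^2>\kappa$ for every $2$-plane $\Pi$ of covectors which contains $dt_E$ for a side edge $E$. Where $(p,S)$ is safe, conditions (a) and (b) hold for every choice of phases on the side edges.

\begin{lemma}\label{lem safe}
Let $\mathcal K$ be a compact set of pairs $(x,U)$ such that $x\in Z$, $\scal(\nabla f_0(x),U)<0$, and the image of $U$ contains $dt_E$ for neither side edge $E$. Then there exists $\varepsilon>0$ such that $(p,S)$ is safe whenever
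\[
|p-\nabla f_0(x)|\le\varepsilon\quad\text{and}\quad|S-\lambda U|\le\varepsilon\lambda
\]
for some $(x,U)\in\mathcal K$ and $\lambda\ge1/\varepsilon$.
\end{lemma}

\begin{proof}
Since $\scal<0$, the form $U$ has rank at least two. If it belonged to $\Sym^2\Pi$, its image would equal $\Pi$. This is excluded for the planes in question, and these form a compact family. The claim follows from compactness and homogeneity in $S$.
\end{proof}

\begin{lemma}\label{lem waves}
There exist $T_2<T_4$ and a positive integer $\ell$ with the following property. For all large multiples $N$ of $\ell^2$, the given function and the phases of the side edges extend smoothly over $K\cap\{t\le(T_4+1)/N\}$ such that (a) holds, (b) holds on the side edges, and for $t\ge T_4/N$
\[
f=f_0+N^{-2}e^{Nt-T_2}\cos\theta,\qquad w_E=v+t.
\]
Moreover, $T_4-T_2$ can be taken arbitrarily large.
\end{lemma}

\begin{proof}
Let $a$ be the functional of Lemma~\ref{lem elliptic} for $f_0$, taken at points of $\{t=0\}$ near $Z$. Consider the functions of $(r,y)$
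\[
\varphi_1=w/\ell^2,\qquad\varphi_2=y_2/\ell,\qquad\varphi_3=v.
\]
As $a$ is positive definite, there is a unique smooth complex function $\alpha_j(r,y)$ with
\[
\re\alpha_j>0,\qquad a(\zeta_j\otimes\zeta_j)=0,\qquad\text{where }\zeta_j=\alpha_j\,dt+i\,d\varphi_j.
\]
It is homogeneous of degree one in $d\varphi_j$. We can therefore fix $\ell$ such that, on $Z$,
\begin{equation}\label{eq rates}
\max\re\alpha_1<\min\re\alpha_2,\qquad\max\re\alpha_2<\min\re\alpha_3.
\end{equation}

Let $\mathcal U_j=\{\re(c\,\zeta_j\otimes\zeta_j):c\in\mathbb C\}\subset\ker a$. For $c\ne0$ these forms are indefinite of rank two, with image $\Span(dt,d\varphi_j)$. For $j=1,2$, the restrictions of $d\varphi_j$ and $d\varphi_{j+1}$ to $T^2$ are linearly independent. Hence $\mathcal U_j\cap\mathcal U_{j+1}=0$, and $\Span(dt,d\varphi_j,d\varphi_{j+1})$ contains $dt_E$ for neither side edge. By Lemma~\ref{lem elliptic}, we may thus apply Lemma~\ref{lem safe} to the unit spheres of $\mathcal U_1\oplus\mathcal U_2$ and $\mathcal U_2\oplus\mathcal U_3$. It also applies to any compact family of indefinite forms in $\Sym^2\Span(dt,dv)$, because an indefinite form of rank two has $\scal<0$.

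Put $\tau=Nt$ and
\[
f=f_0+N^{-2}\re\sum_{j=1}^3\Phi_j(r,y,\tau)e^{iN\varphi_j},
\]
with profiles $\Phi_j$ independent of $N$. For bounded $\tau$ we have $p=\nabla f_0+O(N^{-1})$ and
\[
S=\nabla^2f_0+\re\sum_j\bigl(\partial_\tau^2\Phi_j\,dt^2+2i\,\partial_\tau\Phi_j\,dt\,d\varphi_j-\Phi_j\,d\varphi_j^2\bigr)e^{iN\varphi_j}+O(N^{-1}).
\]
For $t\ge0$, all coefficients may be evaluated at a point of $Z$ within distance $O(N^{-1})$. On a side edge we take this point over an endpoint of $E_0$. Where $\partial_\tau\Phi_j=\alpha_j\Phi_j$, the $j$-th wave contributes an element of $\mathcal U_j$ of norm comparable to $|\Phi_j|$.

Let $\gamma:\R\to[0,1]$ be smooth, with $\gamma=0$ on $(-\infty,0]$ and $\gamma=1$ on $[1,\infty)$. For $\tau\le T_3$ set
\begin{align*}
\Phi_1&=\eta\,\gamma(\tau)\gamma(T_2-\tau)e^{\alpha_1\tau},\\
\Phi_2&=\gamma(\tau-T_1)\gamma(T_3-\tau)e^{\alpha_2(\tau-T_1)},\\
\Phi_3&=\gamma(\tau-T_2)e^{\alpha_3(\tau-T_2)}.
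\end{align*}
The constants $\eta$, $T_1$, $T_2$, $T_3$, $T_4$ are chosen in this order, and $N$ is chosen last.

For $0\le\tau\le1$, conditions (a) and (b) persist if $\eta>0$ is small, since they are strict.

For $1\le\tau\le T_1$, we add an element of $\mathcal U_1\subset\mathcal S_{E_0}\cap\ker a$ to $\nabla^2f_0$. Lemma~\ref{lem elliptic} and condition (b) on $E_0$ give $\scal<-\kappa/3$. Over an endpoint $E_0\cap E$, the same lemma and condition (c) give $\scal<-\kappa/2$. Adding an element of $\mathcal S_{E_0}$ does not change $\dist(A,\mathcal S_{E_0}+\mathcal S_E)$, so $\dist(A,\mathcal S_E)^2>\kappa$ there as well. By compactness, these inequalities survive the errors $O(N^{-1})$.

For $T_1\le\tau\le T_3$, at most two consecutive waves are present. Take $T_1$, then $T_2$, then $T_3$ large. Then the larger wave is arbitrarily large. By \eqref{eq rates}, a wave which is being switched on or off is arbitrarily small relative to the other one. Hence $(p,S)$ is safe by Lemma~\ref{lem safe}.

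For $\tau\ge T_3$, let $\Phi_1=\Phi_2=0$ and
\[
\Phi_3=e^{\alpha(\tau-T_2)},\qquad\alpha=(1-\beta(\tau))\alpha_3+\beta(\tau).
\]
Here $\beta$ increases smoothly from $0$ near $T_3$ to $1$ near $T_4$, and $\beta=1$ afterwards. If $T_4$ is large, we can make $|\tau\beta'|+|\tau\beta''|$ arbitrarily small. Then $\partial_\tau\Phi_3/\Phi_3$ and $\partial_\tau^2\Phi_3/\Phi_3$ are arbitrarily close to $\alpha$ and $\alpha^2$. The forms $\re(c(\alpha\,dt+i\,dv)^2)$ with $|c|=1$ lie in a fixed compact family of indefinite forms, and $|\Phi_3|$ is large if $T_3$ was chosen large. So $(p,S)$ is again safe.

Finally, on each side edge we interpolate convexly between the old phase and $v+t$ in the range $T_1\le\tau\le T_1+1$. The result is a phase, and (b) holds because $(p,S)$ is safe.
\end{proof}

We now let the last wave grow and remove $f_0$. Fix $L>1$ and a smooth $\chi:[0,\infty)\to[0,1]$ with $\chi=1$ on $[0,1]$, $\chi=0$ on $[L,\infty)$, and $|\chi'||f_0|\le1/8$ over $K$.

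Given $\Lambda\ge1$, to be fixed below, choose a smooth function $\Psi$ on $[0,\infty)$ such that $\Psi(u)=u^2$ near $0$, $\Psi''$ is positive and eventually constant, and
\[
\Psi''\ge\Lambda\Psi'^2\qquad\text{where }\Psi\le L.
\]
To obtain $\Psi$, solve $\Psi''=2+\Lambda\omega(u)\Psi'^2$ with $\Psi(0)=\Psi'(0)=0$. Here $0\le\omega\le1$ vanishes near $0$ and equals $1$ outside an initial interval so short that $\Lambda\Psi'^2\le2$ on it. Since $d(\Psi'^2)/d\Psi\le4+2\Lambda\Psi'^2$, the solution passes the level $L$, and we modify it afterwards. Note that $\Psi\asymp u^2$, $\Psi'\asymp u$ and $\Psi''\asymp1$ on $(0,\infty)$.

Fix also a smooth function $\Theta$ with $\Theta,\Theta',\Theta''>0$, equal to $e^u$ for $u\le0$ and to $u^2$ for $u\ge2$. Let $t_N=(T_2+2\log\mu)/N$. For $t\ge T_4/N$ we define
\begin{equation}\label{eq f}
f=F+\psi(t)\cos\theta,\qquad F=\chi(\psi(t))f_0,\qquad w_E=v+t,
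\end{equation}
where
\[
\psi(t)=
\begin{cases}
\mu^2N^{-2}\,\Theta(N(t-t_N)),&t\le t_N+2/N,\\
\Psi(\mu(t-t_N)),&t\ge t_N+2/N.
\end{cases}
\]
For large $N$ this is smooth and continues the function of Lemma~\ref{lem waves}.

The next two lemmas concern the region
\[
\Omega=\{t\ge t_N+2/N,\ \psi\le L\}\subset K\times T^2.
\]
On $\Omega$ we have
\begin{equation}\label{eq psi}
N^2\psi\ge4\mu^2,\qquad\psi'^2\asymp\mu^2\psi,\qquad\psi''\asymp\mu^2,\qquad\psi''\ge\Lambda\psi'^2.
\end{equation}
In particular $\psi'=O(\mu)$, $\psi'=O(N\psi)$ and $N\psi'\gtrsim\mu^2$. Implicit constants may depend on $\Lambda$, whereas constants denoted by $C$ or $C_0$ depend on neither $\Lambda$ nor $N$. Subscripts refer to the frame $e_1,\dots,e_4$. For $i,j\ge2$ the chain rule gives
\[
|F_1-\chi'f_0\psi'|+|F_j|+|F_{ij}|\le C,\qquad|F_{1j}|\le C(1+\psi').
\]
If $\Lambda$ and then $N$ are large, it also gives
\[
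|F_{11}|\le\psi''/8+C(1+\psi'^2)\le\psi''/4.
\]
With $\rho=1+|h|=O(1+N\psi)$, it follows from \eqref{eq jets} that for large $N$
\begin{equation}\label{eq sizes}
\begin{gathered}
|Q|+|\tr D|\le C,\qquad|p_1|+|S_{13}|+|S_{14}|\le C(1+\psi'),\\
|p_2|+|S_{23}|+|S_{24}|+|D|=O(\rho),\\
S_{11}=O(\mu^2),\qquad S_{12}=O(N\psi'),\qquad|S_{22}|\le CN^2\psi.
\end{gathered}
\end{equation}
The bound on $\tr D$ uses the minimality of the slices. Moreover,
\begin{equation}\label{eq detB}
\det B=-\Gamma+O(\mu^2\rho+N\psi'\mu),
\end{equation}
where
\[
\Gamma=m^2\bigl(\psi\cos\theta\,(\psi''\cos\theta+F_{11})+\psi'^2\sin^2\theta\bigr).
\]

\begin{lemma}\label{lem cutoff}
If $\Lambda$ and then $N$ are large, then $\scal<-\kappa$ on $\Omega$.
\end{lemma}

\begin{proof}
Let $G=N^2\psi'^2$, so that $G\asymp N^2\mu^2\psi\gtrsim\mu^4$. Call a term \emph{negligible} if it is $o(G+h^4)$. We claim that
\[
\rho^3,\qquad N^2\psi\rho,\qquad\mu^2\rho^2,\qquad N\psi'\mu\rho
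\]
are negligible. For the first term this holds because $G\to\infty$. The second is $o(G)$ if $\rho\le N^{7/10}$, since $\mu^2=N^{4/5}$, and otherwise it is $O(N^{-1/10}\rho^4)$. For the third, either $\psi\le1/N$ and $\rho=O(1)$, or $\mu^4=o(G)$ and Young's inequality applies. The fourth is the geometric mean of $G$ and the third.

We now estimate the terms in Lemma~\ref{lem formula} using \eqref{eq sizes}. The fourth line is nonpositive. The third line is $O(N^2\psi\rho+\rho(\rho+\mu)^2)$, hence negligible. For the second line, let $b=P$ or $b=MQ$. Then $|b_1|\le C(1+\psi')$ and $b_2=O(\rho)$, so
\begin{align*}
|B(JP,Jb)|&=|S_{11}p_2b_2-S_{12}(p_1b_2+p_2b_1)+S_{22}p_1b_1|\\
&\le C\psi G+O(\mu^2\rho^2+N\psi'\mu\rho+N^2\psi).
\end{align*}
In the first line, $\det D=-k^2h^2+O(\rho)$ and $p_2=-h+O(1)$ imply
\[
(1+|P|^2)\det D\le-k^2h^4+O(\rho^3+\mu^2\rho).
\]
Together with \eqref{eq detB}, this yields
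\[
\tfrac12W^4\scal\le-(1+|Q|^2)\Gamma+C_0\psi G-k^2h^4+o(G+h^4)
\]
for some $C_0\ge1$. Fix $\Lambda\ge16C_0$. There are three cases.
\begin{itemize}
\item If $|\cos\theta|\ge1/2$, then $\Gamma\ge N^2\psi\psi''/8$, while $C_0\psi G\le N^2\psi\psi''/16$ by \eqref{eq psi}. Also $N^2\psi\psi''\asymp G$.
\item If $|\cos\theta|<1/2$ and $\psi\le1/(4C_0)$, then $F=f_0$. Thus $\Gamma\ge3G/4-O(N^2\psi)$, while $C_0\psi G\le G/4$.
\item If $|\cos\theta|<1/2$ and $\psi>1/(4C_0)$, then $|h|\gtrsim N$. Thus $\Gamma$, $G$ and $\psi G$ are all $O(N^2\mu^2)=o(h^4)$.
\end{itemize}
In each case, for some $c>0$,
\[
\tfrac12W^4\scal\le-cG-k^2h^4+o(G+h^4).
\]
Since $W^4\le2h^4+O(1+\psi'^4)=2h^4+o(G)$, we conclude that $\scal\le-k_0^2/2$ for large $N$.
\end{proof}

\begin{lemma}\label{lem edge}
For large $N$ we have $\dist(A,\mathcal S_E)^2>\kappa$ at all points of $\Omega$ which lie over an edge $E$.
\end{lemma}

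\begin{proof}
Write $X=X_E$, so that $X_1=1$ and $X_2=-1/|\nabla v|$.

Suppose first that $\psi\le N^{-3/4}$. Then $F=f_0$, and $W$, $\rho$ and $|M|$ are $O(N^{1/4})$. By \eqref{eq psi} and \eqref{eq detB} we have $|\det B|\gtrsim N^2\mu^2\psi$, while $|B|=O(N^2\psi)$. So both singular values of $B$ are $\gtrsim\mu^2$, and $|SX|\gtrsim\mu^2$. Now \eqref{eq dist} with $Y=SX$ gives
\[
\dist(A,\mathcal S_E)\gtrsim\mu^2N^{-3/4}\to\infty.
\]

Suppose next that $\psi\ge N^{-3/4}$. Then $\psi'\to\infty$ and $N\psi\to\infty$, and \eqref{eq jets} shows that
\begin{align*}
p_1&=\psi'(\cos\theta+\chi'f_0)+O(1),&S_{12}&=-m\psi'\sin\theta+O(\psi'),\\
p_2&=-m\psi\sin\theta+O(1),&S_{22}&=-m^2\psi\cos\theta+O(N\psi).
\end{align*}
For $Y=p_1e_2-p_2e_1$ we obtain
\begin{align*}
S(X,Y)&=X_2(S_{22}p_1-S_{12}p_2)+O(N\mu^2\psi)\\
&=-X_2m^2\psi\psi'\bigl(1+\chi'f_0\cos\theta+o(1)\bigr).
\end{align*}
As $df(Y)=0$, we have $|Y|_g\le W$. Since $|\chi'f_0|\le1/8$, inequality \eqref{eq dist} gives
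\[
\dist(A,\mathcal S_E)\gtrsim N^2\psi\psi'\,W^{-3}.
\]

Assume that the lemma fails along a sequence of points with $N\to\infty$. Then $W^3\gtrsim N^2\psi\psi'$ along this sequence. Because $\psi'^3=O(\mu^2\psi\psi')$, we get $\psi'=o(W)$, and therefore
\[
|h|\to\infty,\qquad W/|h|\to1,\qquad N^2\psi=o(|h|^3),\qquad|df(X)|\gtrsim|h|.
\]
Consider the vectors
\[
\tilde e=e-\frac{df(e)}{df(X)}X,\qquad\tilde e'=e'-\frac{df(e')}{df(X)}X.
\]
They are annihilated by $df$, and the coefficients of $X$ are $O(1/|h|)$. So their $g$-lengths tend to $1$. By \eqref{eq sizes}, $S(X,e)$ and $S(X,e')$ are $O(|h|)$, and $S(X,X)=O(N^2\psi)$. Hence
\[
S(\tilde e,\tilde e')=-kh+O(1+N^2\psi h^{-2})=-kh+o(|h|).
\]
The vector $\tilde e$ lies in the kernel of every form in $\mathcal S_E$. Thus \eqref{eq dist} yields $\liminf\dist(A,\mathcal S_E)\ge k_0>\sqrt\kappa$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm extension}]
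Define $f$ and the phases by Lemma~\ref{lem waves} and \eqref{eq f}. They are unchanged on $\{t\le0\}$. The function $\psi$ reaches the value $L$ at $t=O(1/\mu)$. For large $N$, all vertices of $K$ in $\{t>0\}$ therefore lie in the region $\psi>L$, and so do all edges contained in $\{t>0\}$. We check Definition~\ref{def admissible} in four consecutive ranges of $t$.

The range $0\le t\le T_4/N$ is covered by Lemma~\ref{lem waves}.

For $T_4/N\le t\le t_N+2/N$, the distance to $Z$ is $O(N^{-1}\log N)$. We have $p=\nabla f_0+O(\mu^2/N)$ and
\[
S=\nabla^2f_0+N^2\psi\Bigl(\frac{\Theta''}{\Theta}\cos\theta\,dt^2-2\frac{\Theta'}{\Theta}\sin\theta\,dt\,dv-\cos\theta\,dv^2+O(N^{-1})\Bigr).
\]
Up to the error term, the form in parentheses lies in a fixed compact family of indefinite forms in $\Sym^2\Span(dt,dv)$. Since $N^2\psi\ge e^{T_4-T_2}$, Lemma~\ref{lem safe} shows that $(p,S)$ is safe if $T_4-T_2$ and $N$ are large.

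On $\Omega$ we apply Lemmas~\ref{lem cutoff} and~\ref{lem edge}.

Finally, where $\psi\ge L$ we have $F=0$ and $t\le1$, so the hypotheses of Lemma~\ref{lem block} are satisfied. It gives (a), (b) and (c) in this range.
\end{proof}

\end{document}
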